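\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\AP}{\operatorname{AP}}
\newcommand{\HH}{\operatorname{H}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\run}{\mathbf{g}}

\title{A lower bound for the multicolored five-term progression problem in $\Fp^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that for every $k\geq 5$ and every sufficiently large fixed prime $p$, there are $k$-colored progression-free sets in $\Fp^n$ of size $p^{n-o(n)}$. Thus the multicolored form of the Ellenberg--Gijswijt theorem is false for five-term progressions, and the arithmetic removal lemma for these progressions has no polynomial bound. For large $p$, length four is the only length for which the multicolored growth rate remains unknown. The construction runs a secure multiparty computation inside the set of progressions.
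\end{abstract}

\section{Introduction}

The theorem of Ellenberg and Gijswijt \cite{EG}, which builds on the polynomial method of Croot, Lev and Pach \cite{CLP}, says that subsets of $\Fp^n$ without three-term arithmetic progressions have exponentially small density. The main question that it left open is whether the same holds for longer progressions. Its proof gives a stronger, multicolored statement \cite{BCC,Tao}, and the applications to matrix multiplication \cite{BCC} and to removal lemmas \cite{FL} need this stronger form. In this paper we study the multicolored question for longer progressions.

Fix $k\geq 3$. A \emph{progression} in an abelian group $G$ is a $k$-tuple $(a+tb)_{t=0}^{k-1}$ with $a,b\in G$, where $b=0$ is allowed. We write $\AP(G)$ for the set of progressions in $G$.

\begin{definition}
A \emph{$k$-colored progression-free set} of size $L$ in $G$ is a collection of $k$-tuples $(x_{0,j},\dots,x_{k-1,j})_{j=1}^L$ such that
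\[(x_{0,j_0},\dots,x_{k-1,j_{k-1}})\in\AP(G)\quad\text{if and only if}\quad j_0=\dots=j_{k-1}.\]
\end{definition}

A set without non-trivial $k$-term progressions gives an example, consisting of constant tuples. For $k=3$ and odd $p$, the maximum size in $\Fp^n$ is $\Gamma_p^{n-o(n)}$ for an explicit constant $\Gamma_p<0.92p$. Here the lower bound is due to Kleinberg, Sawin and Speyer \cite{KSS} together with Pebody \cite{Peb}. Lov\'asz and Sauermann \cite{LS} extended this to a single equation in any number of variables. In all these cases, the slice rank method gives an exponential saving and the correct growth rate.

Longer progressions are defined by several equations. The constructions in \cite{EP,LW} have exponentially small density. In the other direction, Karingula and Lovett \cite{KL} showed that for $k\geq 4$ every tensor supported exactly on the progressions has maximal slice rank. This rules out one method, and it leaves open whether another one could prove a multicolored exponential bound. Indeed, Karam \cite{Kar} recently used a new notion of rank to treat uncolored four-term progressions in $\ZZ_4^n$. Our main result shows that for $k\geq 5$ there is no such bound to prove.

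\begin{theorem}\label{thm-main}
For every $k\geq 5$ there is $p_0(k)$ such that for every fixed prime $p\geq p_0(k)$ there exist $k$-colored progression-free sets in $\Fp^n$ of size $p^{n-o(n)}$ as $n\to\infty$.
\end{theorem}

This matches the trivial upper bound $p^n$. It implies that every tensor with support $\AP(\Fp^n)$, over any field, restricts to a diagonal tensor of size $p^{n-o(n)}$. It also has a consequence for the arithmetic removal lemma \cite{KSV,Sha}, which has polynomial bounds for $k=3$ by a theorem of Fox and Lov\'asz \cite{FL}.

\begin{corollary}
Let $k$ and $p$ be as in Theorem \ref{thm-main}, let $C\geq 1$, let $n$ be sufficiently large, and put $\eps=p^{-n/C}$. There are sets $X_0,\dots,X_{k-1}\subseteq\Fp^n$ such that $X_0\times\dots\times X_{k-1}$ contains at most $\eps^Cp^{2n}$ progressions, but at least $\eps p^n$ elements must be deleted to destroy all of them.
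\end{corollary}

Indeed, the color classes of the set in Theorem \ref{thm-main} span exactly $L$ progressions, where $\eps p^n\leq L\leq p^n$, and no two of them share an entry.

We do not settle the case $k=4$, our $p_0(k)$ is very large, and we obtain no new bound for the uncolored problem. Theorem \ref{thm-main} does show that a proof of an exponential bound for uncolored five-term progressions, for large $p$, must use an argument that fails in the multicolored setting.

Here is a rough outline of the proof. Think of the positions $t=0,\dots,k-1$ as \emph{players}, each of whom sees one entry of a progression. We want to pass to a set of progressions that lift to the integers, because there a standard argument with Behrend's construction applies. Three players can force such a lift by confining their suitably rescaled entries to an interval. In \cite{KSS} this step loses a constant factor per coordinate. We avoid the loss by hiding which three players are doing the confining. Among five players, each is confined to $[0,3p/5]$ with probability $3/5$ and lies in the complement otherwise, so that every entry looks nearly uniform. There is room for this because three entries of average size $3p/10$ have sum below $p$. With four players the intervals would be too long.

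The hiding needs a dealer who gives correlated cards to the players, and there are two difficulties. First, a small loss per coordinate is still an exponential loss, so ``nearly uniform'' must be improved to ``uniform''. We achieve this by a recursive correction that is rarely used. Second, there is no dealer. The players simulate one by a secure computation, whose messages are stored in the common differences of coordinates treated earlier. Treating a coordinate uses $o(\log p)$ bits of this storage and creates $\Omega(\log p)$ bits, so for large $p$ the process sustains itself.

Several ingredients come from elsewhere. Faces are Strassen's combinatorial degenerations \cite{Str}; see \cite{CFTZ} for their use in related problems. Lemma \ref{lem-hash} is a version of the hashing argument in \cite{CW,KSS,LS,Str}. Hiding who has the larger weight by a common random shift is the idea behind Littlewood's card paradox \cite{Lit}. The secure computation uses replicated secret sharing \cite{ISN,Mau}, messages with two senders as in \cite{DEK}, and resharing as in \cite{LWZ}. The last step is a variant of the leftover hash lemma \cite{ILL}.

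This paper is organized as follows. After the preliminaries in Section \ref{sect-prelim}, we deduce Theorem \ref{thm-main} from Proposition \ref{prop-block} in Section \ref{sect-main}. Section \ref{sect-cards} constructs the cards, Section \ref{sect-exact} makes the marginals exactly uniform, and Section \ref{sect-mpc} contains the secure computation. We prove Proposition \ref{prop-block} in Section \ref{sect-block}.

\textit{Notation.} From now on $k\geq 5$ is fixed and $p$ is a sufficiently large prime. Implicit constants depend only on $k$ unless subscripts indicate otherwise. For $x\in\Fp$, we write $[x]$ for its representative in $\{0,\dots,p-1\}$. A \emph{box} is a product of finite intervals of integers. A condition is \emph{verifiable in size $S$} if there is a Boolean circuit with $S$ gates and some auxiliary input bits, such that the condition holds if and only if the circuit accepts for some choice of the auxiliary bits.

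\section{Preliminaries on faces and entropy}\label{sect-prelim}

We write $\HH$ for entropy, with natural logarithms, and use its standard properties freely. Recall that $\HH(U)\geq-\log\P(U=U')$, where $U'$ is an independent copy of $U$.

\begin{definition}
Let $E\subseteq V_0\times\dots\times V_{k-1}$ be finite. If $f_t:V_t\to\mathbb R$ are functions such that $\sum_tf_t(v_t)\geq 0$ for all $v\in E$, then the set of $v\in E$ with $\sum_t f_t(v_t)=0$ is a \emph{face} of $E$.
\end{definition}

A face of a face is a face, as one sees by adding a large multiple of the first system of functions to the second. Restricting one entry to a subset gives a face. We say that player $t$ \emph{knows} a quantity on a face if, on this face, the quantity is a function of the $t$-th entry.

\begin{lemma}\label{lem-hash}
Let $Z$ be a face of $\AP(\Fp^n)$. Suppose that there are maps $y_t:\Fp^n\to\ZZ^d$ such that $x\mapsto(y_t(x_t))_t$ is an injection from $Z$ into $\AP(\ZZ^d)$. Let $X$ be a random element of $Z$. Then, as $s\to\infty$, there are $k$-colored progression-free sets in $\Fp^{ns}$ of size at least $\exp(s\min_t\HH(X_t)-o(s))$.
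\end{lemma}

\begin{proof}
Choose $s$ elements of $Z$ whose empirical distribution tends to the distribution of $X$. Let $V_t\subseteq(\Fp^n)^s$ consist of all rearrangements of their $t$-th entries, so that $|V_t|=\exp(s\HH(X_t)+o(s))$. Let $E$ be the set of all progressions in $V_0\times\dots\times V_{k-1}$. For each of them, the non-negative function defining $Z$ has sum zero over the $s$ components. Hence $E\subseteq Z^s$, and we may apply the maps $y_t$ componentwise. By symmetry, each element of $V_t$ lies in $|E|/|V_t|$ members of $E$.

Put $\Delta=\max(s,|E|/\min_t|V_t|)$ and take a prime $P$ between $2k\Delta$ and $4k\Delta$. By Behrend's construction \cite{Beh}, there is a set $B\subseteq\ZZ_P$ of size $Pe^{-O_{p,n}(\sqrt s)}$ without non-trivial three-term progressions. Choose $\xi\in\ZZ_P^{ds}$ and $\alpha,\beta\in\ZZ_P$ uniformly, and keep $v\in V_t$ if $\xi\cdot y_t(v)+\alpha+t\beta\in B$.

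A member of $E$ with image $(a+tb)_t$ survives if and only if $\xi\cdot b+\beta=0$ and $\xi\cdot a+\alpha\in B$. This event has probability $|B|/P^2$ and is independent of $\xi$. Any other member that shares an entry with it has a common difference $b'\neq b$, and for large $s$ also $b'\not\equiv b\pmod P$. So the other member survives with conditional probability at most $1/P$. Therefore the expected number of survivors that share no entry with another survivor is at least
\[\frac{|E||B|}{2P^2}\geq e^{-o(s)}\min_t|V_t|.\]
These survivors form a $k$-colored progression-free set.
\end{proof}

We also need a classical coupling.

\begin{lemma}\label{lem-coupling}
For odd $q$, there are three random variables, each uniform on $\{0,\dots,q-1\}$, whose sum is always $3(q-1)/2$.
\end{lemma}

\begin{proof}
Take $j$ uniform and $j'=(j+(q-1)/2)\bmod q$. Then $3(q-1)/2-j-j'$ runs through the even values for $j\leq(q-1)/2$ and through the odd values for the other $j$.
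\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sect-main}

The following proposition treats a block of $N$ coordinates with the help of an auxiliary progression in a group $G$. Its last part says that the block can supply the auxiliary progression for the next block.

\begin{proposition}\label{prop-block}
For every $\eps>0$ there are $N\geq 1$, a finite abelian group $G$, a face $Z$ of $\AP(G)\times\AP(\Fp^N)$, maps $y_t:G\times\Fp^N\to\ZZ^N$, a homomorphism $\xi:\ZZ^N\to G$ and a random element $(A,X)$ of $Z$ with the following properties.
\begin{itemize}
\item[(i)] For $(a,x)\in Z$, the tuple $(y_t(a_t,x_t))_t$ is a progression, and together with $a$ it determines $x$.
\item[(ii)] $\HH(A_t,X_t)\geq\log|G|+N\log p-\eps N$ for every $t$.
\item[(iii)] If $B$ is the common difference of $Y=(y_t(A_t,X_t))_t$, then $\HH(\xi(B)\mid A,X_t)\geq\log|G|-\eps N$ for every $t$.
\end{itemize}
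\end{proposition}

Here $p$ does not depend on $\eps$.

\begin{proof}[Proof of Theorem \ref{thm-main} assuming Proposition \ref{prop-block}]
Take independent copies $(A^i,X^i,Y^i)$ for $1\leq i\leq s$, and define progressions in $G$ by
\[S^1=A^1,\qquad S^{i+1}=A^{i+1}-\xi(Y^i).\]
Write $S$, $\bar A$ and $\bar X$ for the resulting sequences of length $s$.

Fix a value of $S$. Given $(x^1,\dots,x^s)\in\AP(\Fp^{N})^s$, player $t$ can compute successively $a^1_t=S^1_t$ and $a^{i+1}_t=S^{i+1}_t+\xi(y_t(a^i_t,x^i_t))$. If $(a^i,x^i)\in Z$, then $a^{i+1}$ is a progression by (i). Imposing the conditions $(a^i,x^i)\in Z$ one after another therefore defines a face of $\AP(\Fp^{Ns})$, which contains $\bar X$. By (i) and induction on $i$, the maps $(y_t(a_t^i,x_t^i))_{i\leq s}$ satisfy the hypothesis of Lemma \ref{lem-hash} on this face.

The pair $(\bar X_t,S)$ determines $\bar A_t$. Moreover, given $\bar A$, the sequence $S$ determines $\xi(B^i)$ for $i<s$. So (ii), (iii) and independence give
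\[\HH(\bar X_t,S)\geq\HH(\bar X_t,\bar A_t)+\HH(S\mid\bar X_t,\bar A)\geq sN\log p+(2s-1)\log|G|-2\eps sN.\]
Since $\HH(S)\leq 2s\log|G|$, for large $s$ we obtain $\HH(\bar X_t\mid S)\geq sN(\log p-3\eps)$. The entropy of $\bar X_t$ never exceeds $sN\log p$. Summing the deficits over $t$, we find a value of $S$ conditioned on which every $\bar X_t$ has entropy at least $sN(\log p-3k\eps)$.

Lemma \ref{lem-hash} now gives $k$-colored progression-free sets in $\Fp^n$ of size at least $p^ne^{-3k\eps n-o(n)}$ when $n$ is a multiple of $sN$. Appending zero coordinates gives the same for all $n$. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Two ways of dealing cards}\label{sect-cards}

This section concerns a single coordinate. A \emph{card} $\sigma$ for player $t$ specifies a function $f_{t,\sigma}:\Fp\to\ZZ$. A \emph{deal} is a random pair $(\bs,x)$, where $\bs=(\sigma_t)_t$ is a tuple of cards and $x\in\AP(\Fp)$. The tuples $\bs$ that occur with positive probability are called \emph{legal}. Let $K$ be the least odd integer with $K\geq(\log\log p)^3$.

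\subsection{The ordinary deal}

The first deal has very short cards, and it leaves a lot of freedom in $x$.

\begin{lemma}\label{lem-ordinary}
There is a deal with cards from a box $\Sigma$, and there are functions $y_{t,\sigma}:\Fp\to\ZZ$ for $\sigma\in\Sigma$, with the following properties.
\begin{itemize}
\item[(a)] For legal $\bs$, the sum $\sum_tf_{t,\sigma_t}$ is non-negative on $\AP(\Fp)$ and vanishes at $x$. The functions $y_{t,\sigma_t}$ map its zero set injectively to progressions in $\ZZ$, with common differences of size $O(p)$.
\item[(b)] Each pair $(\sigma_t,x_t)$ takes each value with probability at most $(1+O(1/K))/(p|\Sigma|)$.
\item[(c)] Let $b$ be the common difference of $(y_{t,\sigma_t}(x_t))_t$. Call a value of $(\bs,x_t)$ \emph{good} if, conditioned on it, $b$ lies in each residue class modulo $2^i$ with probability at most $2^{-i/2}$ whenever $1\leq 2^i\leq p^{1/4}$. For each $t$, the pair $(\bs,x_t)$ is good with probability at least $1/10$.
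\item[(d)] A card has $K^{O(1)}$ bits, legality is verifiable in size $K^{O(1)}$, and all probabilities in the deal have a common denominator of size $p^{O(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: linear forms.} A \emph{type} is one of the triples
\[\{0,1,2\},\quad\{1,2,3\},\quad\{2,3,4\},\quad\{0,3,4\},\quad\{0,1,4\}.\]
Each of the players $0,\dots,4$ lies in exactly three types. Put $M_J=2$ for the first three types and $M_J=12$ for the other two. For a type $J=\{t_0<t_1<t_2\}$, define non-zero integers $\mu_t=\mu_t(J)$ by
\[\mu_{t_0}=t_1-t_2,\quad\mu_{t_1}=t_2-t_0,\quad\mu_{t_2}=t_0-t_1,\quad\mu_t=M_J\ \text{ for }t\notin J.\]
Then $\sum_{t\in J}\mu_tz_t=0$ for every progression $z$. Let $z(u,v)\in\AP(\QQ)$ be the progression with $\mu_{t_1}z_{t_1}=u$ and $\mu_{t_2}z_{t_2}=v$. The linear forms $M_Jz_t(u,v)$ and $\ell_t(u,v)=\mu_tz_t(u,v)$ have integer coefficients, and for $t\in J$ the forms $\ell_t$ are $-u-v$, $u$ and $v$. As a function of $t$, the progression $z(1,1)$ has its zero at $t_0+4/3$ for the first three types, and at $24/7$ and $8/5$ for the other two. So $\ell_t(1,1)\neq 0$ for every player $t$.

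Let $L$ be the largest integer up to $p/(5K)$ that is coprime to all the numbers $\ell_t(1,1)$, for all types. Then $L=2\lambda+1$ is odd and $L=p/(5K)-O(1)$. Put $W=\lfloor\sqrt p\rfloor$ and
\begin{align*}
\mathcal H&=\{(u,v)\in\ZZ^2: |u|,|v|,|u+v|\leq\lambda\},\\
U&=\{(u,v)\in\mathcal H: v-u\equiv\lambda+j\!\!\pmod L\text{ for some }0\leq j<W\}.
\end{align*}
Fix an integer $C=O(1)$ with $|\ell_t|\leq CL$ on $\mathcal H$. Without the condition $|u+v|\leq\lambda$, the set $U$ would have $LW$ points, and each $\ell_t$ would take each residue modulo $L$ exactly $W$ times. These points satisfy $|u-v|\geq\lambda-W$. Since $|u+v|+|u-v|=2\max(|u|,|v|)$, the omitted condition can fail only if $\max(|u|,|v|)>\lambda-W/2$. Hence $|U|=LW-O(W^2)$.

\emph{Step 2: the hidden state.} For each player $t$, we assign a set of indices to each type. If $t\leq 4$, the three types containing $t$ get the three residue classes modulo $3$ in $\{1,\dots,3K\}$. The other two types get the integers in the open intervals $(jK+C,(j+1)K-C)$ for $j=3,4$. If $t\geq 5$, the five types get these intervals for $j=0,\dots,4$.

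Choose $J$ uniformly, and choose each $i_t$ uniformly from its set of indices. Couple the three indices with $t\in J$ by Lemma \ref{lem-coupling}, and let the others be independent. Then $\sum_{t\in J}i_t\leq 9(K-1)/2+9<5K$, so
\begin{equation}\label{eq-small-sum}
0<\sum_{t\in J}i_tL<p.
\end{equation}
Put $h=(J,i_0,\dots,i_{k-1})$. For every $(u,v)\in\mathcal H$, the number
\[r_t=i_tL+\ell_t(u,v)\]
lies in $\{0,\dots,p-1\}$, and $t$ and $r_t$ determine $J$. Now choose $(u,v)\in U$ uniformly and independently of $h$. For every $r$ we have
\begin{equation}\label{eq-rank}
\P(r_t=r)\leq\frac15\cdot\frac1{K-2C-1}\cdot\frac W{|U|}=\frac{1+O(1/K)}p.
\end{equation}

\emph{Step 3: the cards.} To \emph{mask} vectors $c_0,\dots,c_{k-1}\in\{0,\dots,R\}^d$, we add to all of them the same independent uniform element of $\{0,\dots,KRd-1\}^d$. Each masked vector lies in the box $\{0,\dots,KRd+R-1\}^d$. Whatever the vectors $c_t$ are, its distribution is at most $e^{1/K}$ times the uniform distribution on this box.

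The card of player $t$ has two parts. Let $e_{J,t}$ be the standard basis vector of $\ZZ^{5k}$ indexed by $(J,t)$. The first part $(\gamma_t,w_t,a_t)$ is obtained by masking
\[\big(e_{J,t},\ \mathbf 1_{t\in J},\ (3K+1-i_t)\mathbf 1_{t\in J}\big)\]
with a mask $\alpha$. From it the player computes $g_t=\prod_{J',t'}\mu_{t'}(J')^{\gamma_t(J',t')}\in\Fp^\times$. There are $g\in\Fp^\times$, $w\geq 0$ and $a\geq 1$, depending only on $\alpha$, such that
\[g_t=g\mu_t,\qquad w_t=w+\mathbf 1_{t\in J},\qquad a_t=a-i_t\ \text{ for }t\in J.\]

The second part is obtained by masking the standard basis vector indexed by $(h,\alpha,t)$ with a mask $\beta$. There are $K^{O(1)}$ such triples. Let $o$ be any fixed function from these triples to an abelian group. By extending $o$ linearly, player $t$ can compute
\begin{equation}\label{eq-deliver}
o(h,\alpha,t)+o^*,\qquad\text{where $o^*$ depends only on $o$ and $\beta$.}
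\end{equation}
Applying this with $o(h,\alpha,t)=-i_tL/g_t\in\Fp$, player $t$ obtains $\theta_t=\theta-i_tL/g_t$, where $\theta$ does not depend on $t$. Thus the card determines the bijection
\[R_t(x)=[g_t(x-\theta_t)]=[i_tL+\mu_tg(x-\theta)]\]
from $\Fp$ to $\{0,\dots,p-1\}$. We complete the deal by putting $x_t=\theta+g^{-1}z_t(u,v)$ modulo $p$, so that $R_t(x_t)=r_t$. Now (b) follows from (\ref{eq-rank}) and the bound for masks. Part (d) is clear, since $K^{O(1)}\leq\log p$.

\emph{Step 4: the functions.} Let $\psi(r)=\max_{i\in\ZZ}(2ir-i^2L)$. For a given $i$, the function $\psi(r)-2ir$ of an integer $r$ is minimal exactly when $|r-iL|\leq\lambda$. Choose an integer $T$ that exceeds $\psi(r)+2a_tr$ for all cards and all $0\leq r<p$. For $t\leq 4$ put
\[\phi_t(r)=\begin{cases}\psi(r)+2a_tr&\text{if }r\leq 3KL+\lambda,\\ T&\text{otherwise,}\end{cases}\]
and for $t\geq 5$ put $\phi_t=0$. For an arbitrary $x'\in\AP(\Fp)$, write $r_t'=R_t(x_t')$ and consider
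\[\Phi(x')=\sum_t(3T)^{w_t}\phi_t(r_t').\]
We have $\sum_{t\in J}r'_t\equiv\sum_{t\in J}i_tL\pmod p$, so $\sum_{t\in J}r'_t\geq\sum_{t\in J}i_tL$ by (\ref{eq-small-sum}). Also
\[\sum_{t\in J}\phi_t(r'_t)\geq\sum_{t\in J}\big(\psi(r'_t)-2i_tr'_t\big)+2a\sum_{t\in J}r'_t.\]
It follows that the left-hand side is minimal exactly when there is $(u',v')\in\mathcal H$ with $r'_t=i_tL+\ell_t(u',v')$ for $t\in J$, and hence for all $t$. Call these progressions the \emph{cell}. On the cell, the two players in $\{0,\dots,4\}\setminus J$ have $\phi_t=T$. Outside the cell, the contribution of $J$ to $\Phi$ is larger by at least $(3T)^{w+1}$, while that of these two players is smaller by at most $2T(3T)^w$. So $\Phi$ is minimal exactly on the cell.

The minimum depends only on $(h,\alpha)$. By (\ref{eq-deliver}), players $0$ and $1$ can compute integers whose difference is this minimum. Let $f_{t,\sigma_t}$ be the $t$-th term of $\Phi$, where player $0$ subtracts the first integer and player $1$ adds the second. Then the cell is the zero set in (a).

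Finally, use (\ref{eq-deliver}) with $o(h,\alpha,t)=-M_Ji_tL/\mu_t\in\QQ$, and put
\[y_{t,\sigma_t}(x'_t)=\big\lfloor M_Jr'_t/\mu_t(J)+o(h,\alpha,t)+o^*\big\rfloor.\]
In the first term, $J$ is the type that the player reads off from $r'_t$, or an arbitrary type if there is none. On the cell, this expression equals $M_Jz_t(u',v')+\lfloor o^*\rfloor$. This proves (a).

\emph{Step 5: proof of (c).} The tuple $\bs$ determines $h$, $\alpha$ and $\beta$. So, given $(\bs,x_t)$, the point $(u,v)$ is uniform on a fiber of $\ell_t$ in $U$. With probability $1/5$ we have $J=\{t_0,t_0+1,t_0+2\}$ with $t_0=t\bmod 2$. In this case $z_{t_0}=u+v$ and $b=z_{t_0+2}-z_{t_0}=-u-2v$. Since $z_t=z_{t_0}+\frac{t-t_0}2b$, the forms $z_t$ and $b$ are a basis of the integer linear forms.

The set $U$ consists of the lattice points in a union of two convex sets. Hence $b$ is conditionally uniform on a union of at most two intervals of integers. Since $\ell_t$ takes $O(L)$ values, with probability at least $1/2$ the fiber has $\Omega(W)$ points. Then each residue class modulo $2^i$ has probability at most $2^{-i}+O(p^{-1/2})$, which is at most $2^{-i/2}$ for $2\leq 2^i\leq p^{1/4}$.
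\end{proof}

\subsection{The special deal}

The second deal has long cards and determines $x$ completely. Its advantage is that one player is left out and can be given any prescribed entry. For a player $e$, let $F(e)$ be the set of the four smallest players other than $e$.

\begin{lemma}\label{lem-special}
For each player $e$ and each $\zeta\in\Fp$, there is a deal in which every $t\neq e$ gets a card from a box $\Sigma_{e,t}$, with the following properties. The boxes and the functions specified by the cards do not depend on $\zeta$.
\begin{itemize}
\item[(a)] For legal $\bs$, the sum $\sum_{t\neq e}f_{t,\sigma_t}$ is non-negative on $\AP(\Fp)$ and its only zero is $x$. Moreover, $x_e=\zeta$.
\item[(b)] For $t\in F(e)$, the pair $(\sigma_t,x_t)$ takes each value with probability at most $(8/7)/(p|\Sigma_{e,t}|)$. For all other $t\neq e$, it is uniform.
\item[(c)] A card has $O(\log p)$ bits. Given $\zeta$ and $\bs$, legality is verifiable in size $O(\log p\,(\log\log p)^2)$. All probabilities in all these deals have a common denominator of size $p^{O(1)}$.
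\end{itemize}
\end{lemma}

\begin{proof}
Choose $x$ uniformly among the progressions with $x_e=\zeta$. Then $x_t$ is uniform for every $t\neq e$. Players outside $F(e)$ have only one possible card, with the zero function.

Choose a triple $J\subseteq F(e)$ uniformly. Take non-zero integers $\mu_t$ for $t\in J$ as in Step 1 above, and put $\mu_t=1$ for the fourth player. Let $q$ be the largest odd integer below $2p/3$. By Lemma \ref{lem-coupling}, choose $r_t$ for $t\in J$ uniform on $\{0,\dots,q-1\}$ with sum $3(q-1)/2<p$. For the fourth player, choose $r_t$ uniform on $\{q,\dots,p-1\}$. Each $r_t$ then takes each value with probability at most $(9/8+O(1/p))/p$.

Choose $g\in\Fp^\times$, $w\in\{0,\dots,99\}$ and $a\in\{1,\dots,p^2\}$ uniformly. All these choices are independent of $x$. The card of $t\in F(e)$ contains
\[g_t=g\mu_t,\qquad\theta_t=r_t-g_tx_t,\qquad w_t=w+\mathbf 1_{t\in J},\qquad a_t=a-2r_t.\]
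Up to an additive constant, its function is $x'_t\mapsto p^{4w_t}(r_t'^2+a_tr'_t)$, where $r'_t=[g_tx_t'+\theta_t]$. Let $m$ be the sum of these four functions at $x$, so that $|m|<p^{500}$. Choose $\beta\in\{1,\dots,p^{501}\}$ uniformly. The first two players in $F(e)$ also have $\beta-m$ and $-\beta$, respectively, on their cards, and these are the additive constants. The sum of the functions now vanishes at $x$.

For a progression $x'\neq x$, we have $\sum_{t\in J}r'_t\equiv\sum_{t\in J}r_t\pmod p$, and hence $\sum_{t\in J}r'_t\geq\sum_{t\in J}r_t$. In passing from $x$ to $x'$, the contribution of $J$ therefore increases by
\[p^{4w+4}\Big(\sum_{t\in J}(r'_t-r_t)^2+a\sum_{t\in J}(r'_t-r_t)\Big)\geq p^{4w+4}.\]
The contribution of the fourth player decreases by at most $p^{4w+3}$. This proves (a).

Given $J$ and all the $r_t$, the pair $(g_t,\theta_t)$ is uniform on $\Fp^\times\times\Fp$. Given also the preceding entries, each further entry of the card is at most $1.01$ times uniform (for $w_t$) or $1+O(1/p)$ times uniform (for the others) on a fixed interval. Given the card, $x_t$ and $r_t$ determine each other. Since $1.01\cdot 9/8<8/7$, we obtain (b).

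To verify legality, use the random choices and the quotients for all reductions modulo $p$ as auxiliary inputs. What remains is a bounded number of additions, comparisons and multiplications of integers with $O(\log p)$ bits. Two $n$-bit integers can be multiplied by a circuit of size $O(n\log n\log\log n)$ \cite{SS}. This gives (c).
\end{proof}

\section{Making the marginals exactly uniform}\label{sect-exact}

We now repair the marginal of one player by occasionally making a special deal to the others without telling that player. The marginals of the special deal are then repaired in the same way.

If $\pi$ is a distribution with $\pi\leq(1+\kappa)\nu$, where $\nu$ is uniform, we call the distribution $\bar\pi=((1+\kappa)\nu-\pi)/\kappa$ its \emph{complement}. We apply this to the distributions of $(\sigma_t,x_t)$. For a special deal and $t\in F(e)$, we use $\kappa=1/7$. For the ordinary deal we use
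\[\kappa=\frac3{7(D-k)},\]
where $D>k$ is an integer with $D=\Theta(K)$, small enough for Lemma \ref{lem-ordinary}(b) to give $\pi\leq(1+\kappa)\nu$. All these complements have a common denominator $Q=p^{O(1)}$. So each can be sampled as a fixed function of a uniform \emph{seed} in $\ZZ_Q$.

Fix a depth $w_0\geq 3$. We generate a \emph{history} $((t_1,\omega_1),\dots,(t_w,\omega_w))$ with $w\leq w_0$ as follows. At length $0$, stop with probability $1-k/D$, and choose each player as $t_1$ with probability $1/D$. At length $0<i<w_0$, stop with probability $3/7$, and choose each member of $F(t_i)$ as $t_{i+1}$ with probability $1/7$. At length $w_0$, stop. The seeds $\omega_i$ are uniform and independent.

Every history has an associated deal. For the empty history, it is the ordinary deal. For $i\geq 1$, the seed $\omega_i$ gives a sample $(\sigma^{(i)},\zeta^{(i)})$ from the complement of the marginal of player $t_i$ in the deal associated with the first $i-1$ steps. The deal associated with the first $i$ steps is then the special deal with $e=t_i$ and $\zeta=\zeta^{(i)}$.

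When the history has stopped, draw $(\bs,x)$ from its associated deal. If $w\geq 1$, give the card $\sigma^{(w)}$ to the player $t_w$ who is left out. A history together with $k$ cards that can arise in this way is called a \emph{legal position}. The \emph{visible history} of a player is the whole history, except that player $t_w$ does not see the last step.

\begin{lemma}\label{lem-uniform}
Conditioned on any visible history of player $t$ of length at most $w_0-2$, the pair consisting of the card of $t$ and $x_t$ is uniform.
\end{lemma}

\begin{proof}
Let $\eta$ be this visible history, and let $\pi$ be the marginal of $t$ in the deal associated with $\eta$. Either the history stopped at $\eta$, or it stopped after exactly one more step, with player $t$. If $\eta$ is empty, the conditional distribution is thus proportional to $(1-\frac kD)\pi+\frac1D\cdot\frac37\bar\pi$. If $\eta$ ends with the player $e$ and $t\in F(e)$, it is proportional to $\frac37\pi+\frac17\cdot\frac37\bar\pi$. Both are multiples of $\pi+\kappa\bar\pi=(1+\kappa)\nu$. In the remaining case the extra step is impossible and $\pi$ is uniform.
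\end{proof}

\begin{lemma}\label{lem-position}
From the visible history and the card, each player $t$ can compute functions $F_t:\Fp\to\QQ$ and $Y_t:\Fp\to\ZZ$ such that the following holds in every legal position. The sum $\sum_tF_t$ is non-negative on $\AP(\Fp)$ and vanishes at $x$, and the $Y_t$ map its zero set injectively to progressions with common differences of size $O(p)$. If the history is empty, these are the functions of Lemma \ref{lem-ordinary}.
\end{lemma}

\begin{proof}
Let $\Lambda$ be an integer exceeding $\max f-\min f$ for every function $f$ specified by a card. Put $m_i=\Lambda^{i-1}f_{t_i,\sigma^{(i)}}(\zeta^{(i)})$. Let $c_{t,i}=1$ if $t=t_i$, and $c_{t,i}=-1/(k-1)$ otherwise. A player $t$ with card $\sigma$ and a visible history of length $w'$ takes
\[F_t=\Lambda^{w'}f_{t,\sigma}+\sum_{i=1}^{w'}c_{t,i}m_i.\]
The function $Y_t$ is $y_{t,\sigma}$ if $w'=0$, and is the constant $y_{t_1,\sigma^{(1)}}(\zeta^{(1)})$ otherwise.

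For $w=0$, the claim is Lemma \ref{lem-ordinary}(a). For $w\geq 1$ and $e=t_w$, we have
\[\sum_tF_t(x'_t)=\Lambda^w\sum_{t\neq e}f_{t,\sigma_t}(x'_t)+\Lambda^{w-1}\Big(f_{e,\sigma^{(w)}}(x'_e)-f_{e,\sigma^{(w)}}(\zeta^{(w)})\Big).\]
By Lemma \ref{lem-special}(a), this vanishes at $x$. At every other progression, the first term is at least $\Lambda^w$, so the sum is positive. At $x$, all the values $Y_t(x_t)$ are equal.
\end{proof}

\section{Secure computation inside a face}\label{sect-mpc}

We next show how the players can check that a position is legal without learning each other's cards. A \emph{procedure} is a fixed sequence of operations of the following kinds.
\begin{itemize}
\item \emph{Guess.} An arbitrary element of a given group $\ZZ_q$, with $q\leq p^{O(1)}$, is stored in binary. The guess may be assigned to one player. The tuple $z_t$ of all guesses assigned to $t$ is the \emph{string} of $t$, and $\mathcal Z_t$ is the set of all possible such tuples.
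\item \emph{Gate.} A Boolean gate is applied to stored bits, and the result is stored.
\item \emph{Input.} Two given players each compute a list of bits from their own string, and this list is stored.
\item \emph{Select.} Three given players each compute an $\mathbb F_2$-linear map from their own string. This map is applied to a given list of stored bits, and the result is stored.
\item \emph{Assert.} The run is rejected unless a given stored bit is $1$, or unless the string of a given player lies in a given set.
\end{itemize}
All guesses come first, and a \emph{run} is a choice of their values. All lengths are fixed in advance. We require that, in a run that has not been rejected so far, the players in an input or selection compute the same thing. Their own computations are unrestricted. The \emph{size} of the procedure is the total number of stored bits read and written by its operations. Its \emph{depth} is the number of stages when operations are done in parallel where possible, each assertion being a stage of its own.

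\begin{lemma}\label{lem-mpc}
Consider a procedure of size $S$ and depth $d$, and let $N'\geq 1$. Let $\run$ be a random accepted run, jointly distributed with random variables $X=(X_0,\dots,X_{k-1})$. Then there are a group
\[G=\ZZ_{2^r}^{N'}\times\prod_i\ZZ_{P_i},\qquad\text{with primes $P_i>p^2$,}\quad r=O(1+S/N'),\quad\log|G|=O(S+N')+O_p(d+r),\]
a face $Z_0$ of $\AP(G)$, maps $G\to\mathcal Z_t$ and a random $A\in Z_0$, such that the following hold.
\begin{itemize}
\item[(a)] For every $a\in Z_0$, the images of $a_0,\dots,a_{k-1}$ are the strings of an accepted run.
\item[(b)] $A$ determines $\run$, its images are the strings of $\run$, and it is independent of $X$ given $\run$.
\item[(c)] $\log|G|-\HH(A_t\mid X_t)\leq\log|\mathcal Z_t|-\HH(z_t\mid X_t)+O_p(d+r)$ for every $t$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct $Z_0$ by repeatedly passing to a smaller face.

\emph{Step 1: messages.} Suppose that two players $i$ and $j$ know $\phi\in\{0,\dots,M-1\}$ on the current face. They can \emph{send} $\phi$ to a third player $l$ as follows. Use a new factor $\ZZ_P$ of $G$, where $P$ is the least prime above $4kp^2M$. Restrict each player's entry in this factor to a representative $y_t\in[0,P/2)$. Then $(y_t)_t$ is a progression in $\ZZ$, so $y_l=c_iy_i+c_jy_j$ for fixed rationals $c_i,c_j$. With $\phi'=\phi+kM$, we have
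\[(y_l-\phi')^2=y_l^2+(\phi'^2-2c_i\phi'y_i)-2c_j\phi'y_j.\]
The three terms on the right are known to $l$, $i$ and $j$, respectively. Hence $y_l=\phi'$ defines a face, on which $l$ knows $\phi$. On this face
\begin{equation}\label{eq-slope}
y_t=\phi+kM+(t-l)b
\end{equation}
for an integer $b$, which we call the \emph{slope} of the message. All slopes $0\leq b<M$ are possible.

\emph{Step 2: secrets.} Let $(u+tv)_t$ be the progression in the factor $\ZZ_{2^r}^{N'}$. Write $u^{(i)},v^{(i)}\in\mathbb F_2^{N'}$ for the binary digits of $u$ and $v$. Suppose that all players know the digits below the $i$-th. Then player $t$ knows $u^{(i)}+tv^{(i)}\in\mathbb F_2^{N'}$, which depends only on the parity of $t$. Players $0$ and $2$ send their vector to every odd player, and players $1$ and $3$ send theirs to every even player. Now all players know the $i$-th digits. We do this for $i=0,\dots,r-1$.

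At the end, all players know all these messages. By (\ref{eq-slope}), every player other than $l$ knows the slopes of the $r$ messages sent to $l$. Reduced modulo $2^{N'}$, these slopes form a list of $rN'$ bits, the \emph{secret} $\mathcal S_l$.

Step 3 needs $\mathcal S_l$ to be an element of a certain product $\mathcal K$ of cyclic groups, with $\log|\mathcal K|=O(S)$. Choose $r$ minimal with $|\mathcal K|\leq 2^{rN'}$, and add unused factors $\ZZ_2$ until $|\mathcal K|>2^{rN'-1}$. We identify $\mathcal K$ with a set of lists of bits, and read all other lists as $0\in\mathcal K$. Each component of a secret is used only once.

\emph{Step 3: running the procedure.} A stored bit is represented as a sum $\sum_ls_l$ in $\mathbb F_2$, where the \emph{share} $s_l$ is known to all players other than $l$. To \emph{reveal} it to $l$, two other players send $s_l$ to $l$.

To input a bit $z$ known to $i$ and $j$, take $s_l$ to be a fresh bit of $\mathcal S_l$ for each $l\notin\{i,j\}$, and put $s_j=0$. The players $i$ and $j$ compute $s_i=z+\sum_{l\neq i}s_l$ and send it to all other players. Additions and constants need no messages. To multiply two stored bits, note that each product $s_ls'_{l'}$ of shares is known to at least two players. We input all these products and add them.

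A guess in $\ZZ_q$ is the sum of $k$ fresh elements of $\ZZ_q$, one from each secret. If it is assigned to $t$, two other players send $t$ the missing summand. The summands are input in binary and added modulo $q$ by a circuit of linear size.

For a selection applied to a stored vector $w$, create two stored vectors $w_1,w_2$ whose shares are fresh parts of the secrets, and put $w_3=w+w_1+w_2$. Reveal each of $w_1,w_2,w_3$ to a different pair among the three players. Each pair applies the linear map and inputs the result, and the three results are added.

To assert a stored bit, reveal it to player $0$ and restrict the entry of player $0$ accordingly. An assertion about a string is such a restriction already.

This defines $Z_0$, and (a) holds by induction along the procedure. We bundle the messages that have the same senders and receiver and are sent at the same time. Then Step 3 uses $O_p(d)$ messages. If their alphabets have sizes $M_i$, then $\sum_i\log M_i=O(S)$ and
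\begin{equation}\label{eq-G}
\log|G|=(k+1)rN'\log 2+\sum_i\log M_i+O_p(d+r).
\end{equation}

\emph{Step 4: the distribution.} Given $\run$, choose $u$ and $v$ uniformly. Choose the secrets uniformly from $\mathcal K^k$, subject to every guess having the value that it has in $\run$. Choose the slope of the $i$-th message of Step 3 uniformly from $\{0,\dots,M_i-1\}$. These choices determine $A\in Z_0$, and (b) holds.

Fix $\run$ and $t$. The entry $A_t$ determines $(u,v)$ and the $k-1$ secrets $\mathcal S_l$ with $l\neq t$, and these are uniform and independent. The parts of $\mathcal S_t$ that are not used for guesses are uniform and independent of them. Every bit that $t$ receives during an input has a fresh bit of $\mathcal S_t$ added to it. In a selection, $t$ receives either nothing or the missing shares of two of $w_1,w_2,w_3$, and any two of these are jointly uniform given everything earlier. So, given $\run$, everything that $t$ receives in Step 3 is uniform and independent, except for the summands of the guesses assigned to $t$ and at most $d$ bits from assertions. Finally, by (\ref{eq-slope}), each message of Step 3 that is sent to another player contributes an independent entry of entropy $\log M_i$. With (\ref{eq-G}), we obtain
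\[\HH(A_t\mid\run)\geq\log|G|-\log|\mathcal Z_t|-O_p(d+r).\]
The string $z_t$ is a function of $A_t$ and also a function of $\run$. Hence, using (b),
\[\HH(A_t\mid X_t)=\HH(z_t\mid X_t)+\HH(A_t\mid z_t,X_t)\geq\HH(z_t\mid X_t)+\HH(A_t\mid\run),\]
which proves (c).
\end{proof}

\section{Proof of Proposition \ref{prop-block}}\label{sect-block}

Given $\eps$, choose $w_0$ large in terms of $p$ and $\eps$, and then let $N$ tend to infinity. For each of $N$ coordinates, independently generate a position and a progression as in Section \ref{sect-exact}. Let $X\in\AP(\Fp^N)$ consist of these progressions. We will encode what each player sees as a nearly uniform string, and check the strings with a procedure whose size is bounded independently of $w_0$.

\subsection{The strings}

A \emph{word} is a sequence $\tau=t_1\dots t_w$ of players that can occur in a history. It is \emph{visible} to $t$ if it does not end in $t$. Let $I_\tau$ be the list, in increasing order, of the coordinates whose history begins with the players in $\tau$. We provide $N_\emptyset=N$ \emph{slots} for the empty word, and $N_\tau=\lceil 2ND^{-1}7^{1-w}\rceil$ slots for a word of length $w\geq 1$. With probability $1-o(1)$, we have $|I_\tau|\leq N_\tau$ for all $\tau$. We condition on this event and put the members of $I_\tau$ into the first slots, in order. There are $k4^{w-1}$ words of length $w\geq 1$, so for large $N$
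\begin{equation}\label{eq-slots}
\sum_{\tau\neq\emptyset}N_\tau=O(N/K),\qquad\sum_{|\tau|\geq w_0-1}N_\tau=O\big((4/7)^{w_0}N\big).
\end{equation}

Player $t$ can read a visible history by moving through visible words. From a visible word $\tau$, the next \emph{move} is to end, to go to $\tau u$ with $u\neq t$, or to go to a word $\tau tu$. The probabilities of these moves do not depend on the seeds, and they are multiples of $1/(49D)$. Fix a map from \emph{symbols} in $\ZZ_{49D}$ to moves under which a uniform symbol gives these probabilities.

The string $z_t$ has one \emph{record} for each slot of each word $\tau$ visible to $t$. A record consists of the seeds of the one or two steps in the move that leads to $\tau$ (none if $\tau=\emptyset$), a symbol, and a card from the box belonging to $t$ and $\tau$. In an occupied slot, we write the true seeds and a uniformly random symbol among those that give the true next move. If this move is to end, we write the true card. All remaining fields are filled uniformly at random.

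From an arbitrary string, player $t$ can recursively reconstruct lists for the visible words, and a visible history and a card for every coordinate, unless one of these lists overflows. We claim that
\begin{equation}\label{eq-strings}
\HH(z_t,X_t)\geq\log|\mathcal Z_t|+N\log p-\eps N/2.
\end{equation}
Fix values of $z_t$ and $X_t$. We bound their probability by a product over the fields. For a symbol in an occupied slot, the probability of the move times the probability of choosing this symbol is $1/(49D)$. Seeds and fillers are uniform. By Lemma \ref{lem-uniform}, the final card and the entry of $X_t$ are uniform as well, unless the visible history has length at least $w_0-1$. Each such exception costs a factor of at most $p^{O(1)}$, and the conditioning costs a factor of at most $2$. By (\ref{eq-slots}), the probability is at most
\[2|\mathcal Z_t|^{-1}p^{-N}p^{O((4/7)^{w_0}N)},\]
which gives (\ref{eq-strings}).

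\subsection{The procedure}

The procedure guesses the strings, and each player asserts that none of that player's lists overflows. It also guesses an \emph{outcome} for every slot of every word $\tau$, which is either ``stop'' or a player $u$ such that $\tau u$ is a word, as well as the auxiliary bits needed below. These further guesses are not assigned to anyone.

The words are processed in order of length. When $\tau$ is reached, all players to whom $\tau$ is visible will have computed the same list $I_\tau$. Two of them input which slots are occupied. Suppose that $\tau=\tau'e$ is non-empty. Then at least $k-2\geq 3$ players know both $I_{\tau'}$ and $I_\tau$. So a selection can copy, into each occupied slot of $\tau$, the records of the same coordinate at $\tau'$. The following conditions are then checked for all occupied slots. Each of the three is asserted before the next is begun.
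\begin{enumerate}
\item The records agree on the seed of the last step. If a record contains two seeds, the earlier one agrees with the records at $\tau'$.
\item The symbols agree with the outcome. If the outcome is ``stop'', every player who sees $\tau$ has the move ``end''. If the outcome is $u$, then $u$ has the move ``end'' or a move to a word $\tau uu'$, and the other players who see $\tau$ move to $\tau u$. If $\tau=\tau'e$, the symbol of $e$ at $\tau'$ gives ``end'' in the first case and the move to $\tau u$ in the second.
\item If the outcome is ``stop'', the cards at $\tau$ are legal for the deal associated with the history. If $\tau=\tau'e$ has length $w$, we also require the card of $e$ at $\tau'$ to be $\sigma^{(w)}$. For this check, two players compute $(\sigma^{(w)},\zeta^{(w)})$ from their seeds and input it.
\end{enumerate}
By the second condition at $\tau$ and at its parent, every player other than $u$ puts into $I_{\tau u}$ exactly those members of $I_\tau$ whose outcome is $u$. So the lists agree by induction. By the first condition, the seeds agree too. Thus the requirement on inputs and selections holds. In an accepted run, the outcomes and seeds define a legal position for every coordinate, and each string gives the correct visible history and card.

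Conversely, our random strings extend to an accepted run $\run$. We choose the additional guesses as a fixed function of the strings. Then $\run$ determines the positions, and it is independent of $X$ given the positions.

Each slot of the empty word costs $K^{O(1)}$, including the selections for its children. Every other slot costs $O(\log p\,(\log\log p)^2)$. By (\ref{eq-slots}) and the choice of $K$, the size is
\[S=NK^{O(1)}+O\Big(\frac NK\log p\,(\log\log p)^2\Big)=O\Big(\frac{N\log p}{\log\log p}\Big),\]
with implicit constants that do not depend on $w_0$. The depth is $O_{p,w_0}(\log N)$.

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop-block}]
Apply Lemma \ref{lem-mpc} with $N'=\lfloor N/40\rfloor$. Put $R=\lfloor\frac14\log_2p\rfloor$. Since $p$ is large in terms of $k$, the bound on $S$ gives, for large $N$,
\begin{equation}\label{eq-budget}
|G|\leq 2^{RN'},\qquad\text{and in particular}\quad r\leq R.
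\end{equation}
For $a\in Z_0$, player $t$ obtains from $a_t$ the functions $F_t$ and $Y_t$ of Lemma \ref{lem-position} for every coordinate. The sum of all the $F_t$ over all players and coordinates is non-negative on $Z_0\times\AP(\Fp^N)$. Let $Z$ be its zero set, and let $y_t$ be given by the $N$ functions $Y_t$. Then $(A,X)\in Z$, and (i) follows from Lemma \ref{lem-position}. Property (ii) follows from (\ref{eq-strings}) and Lemma \ref{lem-mpc}(c).

For (iii), fix $t$ and condition on $(A,X_t)$. By Lemma \ref{lem-mpc}(b), the coordinates of $B$ are then independent. By Lemma \ref{lem-ordinary}(c) and the law of large numbers, with probability $1-o(1)$ at least $N/20$ coordinates have the empty history and a good pair $(\bs,x_t)$. Suppose that this holds, and let $\delta$ be the difference of two independent copies of $B$. Then
\[\P(\delta\in 2^i\ZZ^N)\leq 2^{-iN/40}\leq 2^{-iN'}\qquad\text{for }0\leq i\leq R.\]

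Let $\xi:\ZZ^N\to G$ be a uniformly random homomorphism. The entries of $\delta$ have size $O(p)$, so a non-zero $\delta$ is non-zero modulo every $P_i$. For such a $\delta$, the probability that $\xi(\delta)=0$ is $2^{iN'}/|G|$, where $i\leq r$ is maximal with $\delta\in 2^i\ZZ^N$. Using (\ref{eq-budget}), we get
\[\P(\xi(\delta)=0)\leq\P(\delta=0)+\sum_{i=0}^r\frac{2^{iN'}}{|G|}\P(\delta\in 2^i\ZZ^N)\leq\frac{r+2}{|G|}.\]
By Jensen's inequality, the conditional entropy of $\xi(B)$ is at least $\log|G|-\log(r+2)$ on average over $\xi$. The exceptional values of $(A,X_t)$ have probability $o(1)$, and $\log|G|=O_p(N)$. So the non-negative quantity
\[\sum_t\big(\log|G|-\HH(\xi(B)\mid A,X_t)\big)\]
has average $o(N)$ over $\xi$. For large $N$, some $\xi$ therefore satisfies (iii).
\end{proof}

\end{document}
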